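\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\DeclareMathOperator{\Map}{\mathsf{Map}}
\DeclareMathOperator{\Emb}{\mathsf{Emb}}
\DeclareMathOperator{\Aut}{\mathsf{Aut}}
\DeclareMathOperator{\BAut}{\mathsf{BAut}}
\DeclareMathOperator{\Alg}{\mathsf{Alg}}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\End}{\mathsf{End}}
\DeclareMathOperator{\Psh}{\mathsf{PShv}}
\DeclareMathOperator{\sign}{\mathsf{sign}}
\DeclareMathOperator*{\colim}{\mathsf{colim}}
\def\disk{\mathcal{D}\mathsf{isk}}\def\mfld{\mathcal{M}\mathsf{fld}}
\def\spaces{\mathsf{Spaces}}\def\sm{\mathsf{sm}}
\def\BO{\mathsf{BO}}\def\SO{\mathsf{SO}}\def\BSO{\mathsf{BSO}}
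\def\Top{\mathsf{Top}}\def\GTop{\mathsf{G}/\mathsf{Top}}
\def\sB{\mathsf B}\def\sF{\mathsf F}\def\sO{\mathsf O}
\def\cE{\mathcal E}\def\cL{\mathcal L}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\cQ{\mathcal Q}\def\cV{\mathcal V}\def\cY{\mathcal Y}\def\cZ{\mathcal Z}
\def\CC{\mathbb C}\def\EE{\mathbb E}\def\QQ{\mathbb Q}
\def\RR{\mathbb R}\def\TT{\mathbb T}\def\ZZ{\mathbb Z}
\def\ot{\otimes}

\begin{document}

\title{Closed manifolds with the same factorization homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The factorization homology of a topological $n$-manifold $M$, for all coefficients at once, is encoded by the presheaf of embeddings of disks into $M$. Ayala and Francis asked when this presheaf determines $M$. We prove that in every dimension $n\geq 6$ there are infinitely many pairwise non-homeomorphic closed manifolds with equivalent presheaves. Every closed oriented manifold of dimension $4k+3\geq 7$ with torsion in its fundamental group belongs to such a family. For finite fundamental groups, and for a large class of torsion-free ones, we show that every element of the Wall surgery group has a multiple whose action leaves factorization homology unchanged. These equivalences come from an integral property of the little disks operad: the image of $\pi_3\SO(5)$ in $\pi_3\Aut(\cE_5)$ is finite.
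\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Factorization homology assigns to an $n$-manifold $M$ and an $n$-disk algebra $A$ an object $\int_MA$, assembled from the values of $A$ on the disks in $M$. Ayala and Francis \cite{af} characterized the resulting functors as the homology theories for $n$-manifolds. They observed that the dependence on $M$ passes through one object, the presheaf $\EE_M=\Emb(-,M)$ on finite disjoint unions of Euclidean spaces. This presheaf is itself a value of factorization homology, so two manifolds have the same factorization homology for all coefficients exactly when their presheaves are equivalent. The introduction of \cite{af} asks when $\EE_M$ suffices to recover $M$. We show that for closed manifolds of high dimension it often does not.

\smallskip

Earlier work points in both directions. The presheaf determines the configuration spaces of $M$, and Longoni and Salvatore \cite{ls} showed that these distinguish some homotopy equivalent lens spaces. On the other hand, the smooth version of the presheaf misses exotic smooth structures in dimension four, by Knudsen and Kupers \cite{knk}. Krannich and Kupers \cite{kk1} showed that it does not capture the moduli spaces of high-dimensional manifolds. Closest to our results is the theorem of Krannich, Kupers, and Mezher \cite{kkm} that certain exotic spheres are not detected by any finite truncation of the smooth presheaf. The manifolds which are shown to be indistinguishable in these works are homeomorphic. In dimensions at least five, \cite{kkm} records that not even a pair of non-diffeomorphic closed manifolds with equivalent untruncated presheaves was known.

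\begin{theorem}\label{thm.all}
For each $n\geq 6$ there are closed smooth $n$-manifolds $M_0,M_1,M_2,\dots$, no two of which are homeomorphic, such that $\EE_{M_k}\simeq\EE_{M_0}$ for all $k$. In particular there are equivalences
\[
\int_{M_k}A~\simeq~\int_{M_0}A~,
\]
natural in the $n$-disk algebra $A$. The presheaves of smooth embeddings are equivalent as well.
\end{theorem}

These examples have free abelian fundamental group. When there is torsion in the fundamental group, one need not choose the manifold at all.

\begin{theorem}\label{thm.torsion}
Let $M$ be a closed connected oriented topological manifold of dimension $n\geq 7$. Suppose that either
\begin{enumerate}
\item $n\equiv 3\bmod 4$ and $\pi_1M$ has a nontrivial element of finite order, or
\item $n\equiv 1\bmod 4$ and $\pi_1M$ is finite, with an element not conjugate to its inverse.
\end{enumerate}
Then there are infinitely many pairwise non-homeomorphic closed manifolds $M'$, simple homotopy equivalent to $M$, with $\EE_{M'}\simeq\EE_M$. If $M$ is smooth, they can be taken smooth and with equivalent smooth presheaves.
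\end{theorem}

Thus factorization homology does not determine $\RR P^7$, nor any lens space of dimension at least seven and order at least three.

\smallskip

Surgery theory explains what is lost. An equivalence of presheaves preserves the tangent bundle and the stable collapse map \cite[\S\S2.2--2.3]{kkm}, so its underlying homotopy equivalence has trivial normal invariant. If that homotopy equivalence is simple, the two manifolds therefore differ by the action $M\mapsto x\cdot M$ of an element $x$ of the Wall group. Our next result says that, up to multiples, there is no further constraint.

\begin{theorem}\label{thm.wall}
Let $M$ be a closed connected oriented topological manifold of dimension $n\geq 6$ with fundamental group $\Gamma$. Suppose that $\Gamma$ is finite, or that the assembly map
\begin{equation}\label{assembly}
\bigoplus_{i\geq 1}H_{n+1-4i}(\Gamma;\QQ)\longrightarrow L^s_{n+1}(\ZZ\Gamma)\ot\QQ
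\end{equation}
is surjective. Then for every $x\in L^s_{n+1}(\ZZ\Gamma)$ there is an integer $c>0$ with $\EE_{cx\cdot M}\simeq\EE_M$.
\end{theorem}

The second hypothesis holds for all groups of cohomological dimension at most $n$ which satisfy the $L$-theoretic Farrell--Jones conjecture.

\smallskip

All three theorems come from one fact about the action of rotations on the little disks operad.

\begin{theorem}\label{thm.rot}
The image of $\ZZ\cong\pi_3\SO(5)\to\pi_3\Aut(\cE_5)$ has order dividing $96$.
\end{theorem}

The operad here is neither completed nor truncated. The analogous vanishing in real homotopy theory follows from work of Khoroshkin and Willwacher \cite{kw}. It does not imply the theorem, since the homotopy groups of $\Aut(\cE_n)$ need not be finitely generated \cite{kk1}. Our proof, in Section~\ref{sec.rot}, is modeled on Sullivan's proof of the Adams conjecture \cite{sullivan}. It uses the idea of Boavida de Brito and Horel \cite{bh} of transporting the Grothendieck--Teichm\"uller action from $\cE_2$ to $\cE_n$ by additivity. The compatibility of this action with rotations was exploited rationally in \cite{bch}.

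\smallskip

The rest of the argument runs as follows. A nullhomotopy in Theorem~\ref{thm.rot} gives a family of automorphisms of $\RR^n$, regarded as an $\cE_n$-algebra in manifolds. Integrating it gives automorphisms of presheaves which twist the first Pontryagin class. In Section~\ref{sec.sym} we show that near certain hypersurfaces these automorphisms are induced by diffeomorphisms. Cutting and regluing by such a diffeomorphism does not change the presheaf, because the automorphism extends over one side. It does change secondary signature invariants, which we compute in Sections~\ref{sec.rho} and~\ref{sec.wall}. To transfer an example into an arbitrary manifold we concentrate it near a $2$-skeleton. This technique, recalled in Section~\ref{sec.psh}, adapts the isotopy extension theorem of \cite{knk} and the $2$-type invariance argument of \cite{kk1}. Producing $\rho$-invariants from circle bundles goes back to the classification of fake lens spaces \cite[\S14]{wall}, and using them to distinguish manifolds as in Theorem~\ref{thm.torsion}(1) is due to Chang and Weinberger \cite{cw}.

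\smallskip

We do not determine the least multiple $c$ in Theorem~\ref{thm.wall}. We also do not address dimensions below six, or how much of Whitehead torsion the presheaf detects.

\subsubsection*{\bf Conventions on $\infty$-categories}
Operads are $\infty$-operads, possibly with many colors, and limits, colimits, and mapping spaces are those of $\infty$-categories. Our reference is \cite{ha}. We use the additivity theorem with tangential structures (\cite[\S5.4.2]{ha}, see also \cite{kk2}): for spaces $B$ over $\BO(a)$ and $B'$ over $\BO(b)$, the product of manifolds induces an equivalence
\begin{equation}\label{additivity}
\Alg_{\disk_{a+b}^{B\times B'}}(\cV)~\simeq~\Alg_{\disk_a^B}\bigl(\Alg_{\disk_b^{B'}}(\cV)\bigr)~,
\end{equation}
naturally in $B$ and $B'$. In particular $\cE_a\ot\cE_b\simeq\cE_{a+b}$, equivariantly for $\sO(a)\times\sO(b)$.

\subsubsection*{\bf Notation}
\begin{itemize}
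\item $\mfld_n^{\sm}$ is the $\infty$-category of interiors of compact smooth $n$-manifolds and smooth embeddings. $\disk_n^{\sm}$ is the full subcategory of finite disjoint unions of Euclidean spaces. Both are symmetric monoidal under disjoint union.
\item $\cP_n=\Psh(\disk_n^{\sm})$, with Day convolution and internal hom $\Hom$.
\item $E_N\in\cP_n$ is the presheaf of smooth embeddings into the interior of $N$. Its topological counterpart is $\EE_N$.
\item A \emph{$k$-handlebody} is a compact smooth manifold built from handles of index at most $k$.
\item $\TT$ is the circle group.
\end{itemize}

\section{Presheaves on disks}\label{sec.psh}

We explain here how to glue presheaves and how to take complements in them.

\subsection{Universal coefficients}

The Yoneda embedding $y\colon\disk_n^{\sm}\to\cP_n$ is an $n$-disk algebra, and $\int_Ny\simeq E_N$. The same holds in the topological setting. The general properties of factorization homology (\cite[\S3]{af}, and \cite[\S2]{aft} for smooth manifolds) thus give the following.
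\begin{itemize}
\item The functor $N\mapsto E_N$ is symmetric monoidal. For a closed $(n-1)$-manifold $Q$ the presheaf $A_Q:=E_{Q\times\RR}$ is an associative algebra, and $E_V$ is an $A_Q$-module if $\partial V=Q$.
\item (Excision.) $E_V\ot_{A_Q}E_C\simeq E_{V\cup_QC}$, and likewise for topological manifolds.
\item (Pushforward.) For a smooth fiber bundle $f\colon N'\to N$, we have
\[
\colim_{U\in\disk^{\sm}_{/N}}E_{f^{-1}U}~\simeq~E_{N'}~.
\]
The $\infty$-category $\disk^{\sm}_{/N}$ is sifted.
\item (Comparison.) Left Kan extension from smooth to topological disks is symmetric monoidal, preserves colimits, and carries $E_N$ to $\EE_N$.
\end{itemize}

Call a presheaf $X$ \emph{unital} if $X(\emptyset)$ is contractible. The empty manifold is initial, so a unital presheaf is a weakly contractible colimit of representables. The tangent classifier on disks extends to a colimit preserving functor
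\[
\cP_n\longrightarrow\spaces_{/\BO(n)}~,\qquad X\mapsto|X|~,
\]
which carries $E_N$ to the tangent classifier of $N$. Coproducts preserve weakly contractible colimits in each variable, so on unital presheaves this functor is symmetric monoidal with respect to coproducts. For coproducts, every object is an algebra in a unique way, and a module over it is an object under it. Hence an equivalence of $A_Q$-modules $E_V\simeq E_{V'}$ has an underlying homotopy equivalence $V\simeq V'$ relative to $Q$.

\subsection{Complements}

We use the convergence of embedding calculus in the following form.

\begin{theorem}[\cite{gw,gk,bw}]\label{convergence}
Let $C$ be an $n$-dimensional $(n-3)$-handlebody and $N\in\mfld_n^{\sm}$. Then $\Emb^{\sm}(\mathring C,N)\to\Map(E_C,E_N)$ is an equivalence.
\end{theorem}

Evaluation at $\emptyset$ is a symmetric monoidal functor $\cP_n\to\spaces$, left adjoint to the constant presheaf functor. This adjunction passes to algebras and modules. Its units are the vertical arrows in the next statement.

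\begin{lemma}\label{complement}
Let $C\subset N$ be an $(n-3)$-handlebody of codimension zero, and let $V=N\smallsetminus\mathring C$. The following are pullback squares, of $A_{\partial C}$-modules and of algebras respectively:
\[
\xymatrix{
E_V\ar[r]\ar[d]&\Hom(E_C,E_N)\ar[d]&A_{\partial C}\ar[r]\ar[d]&\End(E_C)\ar[d]\\
\ast\ar[r]&\Map(E_C,E_N)&\ast\ar[r]&\Map(E_C,E_C)~.
}
\]
The top arrows are adjoint to the gluing map and to the action map.
\end{lemma}

\begin{proof}
It suffices to check this after evaluating on each $U\in\disk_n^{\sm}$. We have $\Hom(E_C,E_N)(U)\simeq\Map(E_{U\sqcup C},E_N)$. By Theorem~\ref{convergence}, the claim for the first square is then that
\[
\Emb^{\sm}(U,N\smallsetminus C)\longrightarrow\Emb^{\sm}(U\sqcup\mathring C,N)\longrightarrow\Emb^{\sm}(\mathring C,N)
\]
is a fiber sequence. This is the isotopy extension theorem. On underlying presheaves, the second square is the case in which $N$ is $C$ with an open collar attached.
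\end{proof}

\begin{cor}\label{rigid}
Let $C$ be an $n$-dimensional $(n-3)$-handlebody. Two automorphisms of the algebra--module pair $(A_{\partial C},E_C)$ are homotopic if their underlying automorphisms of $E_C$ are homotopic.
\end{cor}

\begin{proof}
By \cite[\S4.7.1]{ha}, the fiber of $\Aut(A_{\partial C},E_C)\to\Aut(E_C)$ over the identity is the space of automorphisms of $A_{\partial C}$ as an algebra over $\End(E_C)$. Since $A_{\partial C}(\emptyset)\simeq\ast$, the space of algebra maps from $A_{\partial C}$ to any constant algebra is contractible. The second square of Lemma~\ref{complement} then shows that
\[
\Map_{\Alg}(A_{\partial C},A_{\partial C})\longrightarrow\Map_{\Alg}\bigl(A_{\partial C},\End(E_C)\bigr)
\]
is an equivalence. So the fiber in question is contractible.
\end{proof}

\subsection{Substitution}

\begin{definition}
Let $V$ be a compact smooth $n$-manifold with boundary $Q$. A \emph{substitute} for $V$ is a compact smooth $n$-manifold $V'$ with boundary $Q$, together with an equivalence of $A_Q$-modules $E_V\simeq E_{V'}$ whose underlying homotopy equivalence is simple.
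\end{definition}

\begin{lemma}\label{replace}
Let $V$ be a locally flat codimension zero submanifold of a closed topological manifold $M$, and let $M'$ be obtained by replacing $V$ with a substitute. Then $\EE_{M'}\simeq\EE_M$, and $M'$ is simple homotopy equivalent to $M$. If $M$ and the embedding are smooth, then $E_{M'}\simeq E_M$.
\end{lemma}

\begin{proof}
The equivalences follow from comparison and excision. The assertion about simple homotopy type is the sum formula for Whitehead torsion.
\end{proof}

The next result concentrates an equivalence of presheaves near a $2$-skeleton.

\begin{prop}\label{concentrate}
Let $N$ and $N'$ be closed connected smooth manifolds of dimension $n\geq6$, and let $\varphi\colon E_N\to E_{N'}$ be an equivalence with $|\varphi|$ simple. Write $N=V\cup C$, where $V$ is the union of the handles of index at most $2$. Then $N'\cong V'\cup C$ for a substitute $V'$ for $V$, and the induced homotopy equivalence $V\cup C\simeq V'\cup C$ is $|\varphi|$.
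\end{prop}

\begin{proof}
The dual handles exhibit $C$ as an $(n-3)$-handlebody. By Theorem~\ref{convergence}, the composite $E_C\to E_N\to E_{N'}$ is induced by an embedding $C\hookrightarrow N'$. Let $V'$ be the complement of its interior. Composition with $\varphi$ identifies the right and bottom arrows in the first square of Lemma~\ref{complement} for $C\subset N$ with those for $C\subset N'$. It therefore identifies the pullbacks $E_V$ and $E_{V'}$ as modules, compatibly with the gluing maps. Finally $\pi_1V\cong\pi_1N$, so the sum formula identifies the torsion of $V\simeq V'$ with that of $|\varphi|$.
\end{proof}

Such handlebodies are easy to embed.

\begin{lemma}\label{embed}
Let $n\geq 6$, let $V$ be an oriented parallelizable $n$-dimensional $2$-handlebody, and let $N$ be an oriented smooth $n$-manifold. Each map $u\colon V\to N$ with $u^*w_2(N)=0$ is homotopic to an orientation preserving embedding. Any finite collection of $2$-handlebodies in $N$ can be made disjoint by isotopies.
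\end{lemma}

\begin{proof}
The bundle $u^*TN$ is trivial, so $u$ is homotopic to an orientation preserving immersion by Smale--Hirsch theory. A $2$-handlebody shrinks into any neighborhood of a $2$-dimensional spine. Both claims now follow by general position.
\end{proof}

A closed topological manifold $M$ of dimension $n\geq6$ has a handle decomposition \cite{ks}. We write $M^{(2)}$ for the interior of the union of its handles of index at most $2$. The pair $(M,M^{(2)})$ is $2$-connected, and $M^{(2)}$ is smoothable because $\Top/\sO$ is $2$-connected \cite{ks}. We fix a smoothing, the given one if $M$ is smooth. Lemma~\ref{embed} then applies to maps into $M$, which deform into $M^{(2)}$.

\section{Rotations of the little disks operad}\label{sec.rot}

This section proves Theorem~\ref{thm.rot}. We first work one prime $p$ at a time, testing $\cE_5$ against operads with strong finiteness properties.

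\subsection{$p$-finite operads}

A space is \emph{$p$-finite} if it is truncated, has finitely many components, and its homotopy groups are finite $p$-groups. Such spaces are closed under finite limits and extensions.

\begin{definition}
An operad $\cQ$ is \emph{$p$-finite} if its space of colors and all of its spaces of operations are $p$-finite and $t$-truncated, for a single $t$. For any operad $\cO$, we write $\sF_\cO$ for the functor $\cQ\mapsto\Map(\cO,\cQ)$ on $p$-finite operads.
\end{definition}

\begin{lemma}\label{finite}
If $\cQ$ is $p$-finite, then so is the operad $\Alg_{\cE_k}(\cQ)$.
\end{lemma}

\begin{proof}
By additivity we may take $k=1$, and work with associative algebras in the symmetric monoidal envelope of $\cQ$. Unitality is a property of nonunital algebras and their maps \cite[\S5.4.3]{ha}, so we may disregard units. The space of algebra structures on an object is the limit of the tower of spaces of $A_i$-structures, and the same holds for spaces of algebra maps \cite[\S4.1.6]{ha}. Each fiber at the $i$th step is a space of extensions, over a disk of dimension at least $i-2$, of a map from its boundary to a space of operations of $\cQ$. These fibers are $p$-finite and $t$-truncated, and they are contractible for $i>t+3$.
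\end{proof}

Additivity now gives an equivalence $\sF_{\cE_5}(\cQ)\simeq\sF_{\cE_2}(\Alg_{\cE_3}(\cQ))$. There results a commutative square of pointed spaces
\begin{equation}\label{square}
\begin{gathered}
\xymatrix{
\BSO(2)\times\BSO(3)\ar[r]\ar[d]&\BSO(5)\ar[d]^-j\\
\BAut(\sF_{\cE_2})\times\BSO(3)\ar[r]&\BAut(\sF_{\cE_5})~.
}
\end{gathered}
\end{equation}

\subsection{The Grothendieck--Teichm\"uller action}

The dendroidal nerve embeds operads fully faithfully into presheaves on the category of trees \cite{cm,chh}. Let $\widehat{\cE}_2$ be the objectwise pro-$p$ completion of the nerve of $\cE_2$. We use two facts about it, for which see \cite{bh}. First, its value on a tree is the product, over the vertices, of the classifying spaces of the pro-$p$ completed pure braid groups. Second, the pro-$p$ Grothendieck--Teichm\"uller group acts on $\widehat{\cE}_2$, and its action on $\pi_1\widehat{\cE}_2(2)=\ZZ_p$ is through a surjection onto $\ZZ_p^\times$.

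\begin{lemma}\label{gt}
Let $q$ be an integer prime to $p$, and let $[q]$ be the self-map of $\BSO(2)$ induced by the $q$th power. There is an element $\gamma\in\pi_1\BAut(\sF_{\cE_2})$ whose action on pointed homotopy classes carries the rotation map $z\colon\BSO(2)\to\BAut(\sF_{\cE_2})$ to $z\circ[q]$.
\end{lemma}

\begin{proof}
The nerve of a $p$-finite operad $\cQ$ is objectwise $p$-finite. Thus $\sF_{\cE_2}(\cQ)\simeq\Map(\widehat{\cE}_2,\cQ)$, and $z$ factors through $\cZ:=\BAut(\widehat{\cE}_2)$. It suffices to prove the statement in $\cZ$.

The values of $\widehat{\cE}_2$ are $1$-truncated, so $\cZ$ is $2$-truncated. A pointed map $\BSO(2)\to\cZ$ is therefore determined by its effect on $\pi_2$. An element of $\pi_2\cZ$ is a family of central elements in the fundamental groups of the values of $\widehat{\cE}_2$, compatible with all structure maps. By the product decomposition, such a family is determined by its values on corollas. By composition along binary trees, it is then determined by its value in arity two. So $\pi_2\cZ\to\pi_1\widehat{\cE}_2(2)=\ZZ_p$ is injective. This map is $\pi_1\cZ$-equivariant, and we take for $\gamma$ a Grothendieck--Teichm\"uller element acting on $\ZZ_p$ by $q$.
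\end{proof}

The group $\pi_4\BSO(5)\cong\ZZ$ is detected by the first Pontryagin class. Let $a$ be the element with $p_1=4$. It is twice a generator, and it comes from $\pi_4\BSO(3)$.

\begin{prop}\label{padic}
For every prime $p$, the class $48a$ vanishes in $\pi_4\BAut(\sF_{\cE_5})$.
\end{prop}

\begin{proof}
Write $\cY=\BAut(\sF_{\cE_5})$. Take $q$ and $\gamma$ as in Lemma~\ref{gt}, and regard $\gamma$ as an element of $\pi_1\cY$ through~(\ref{square}). We compute its action in two ways. Since $\gamma$ and $a$ come from different factors of the product in~(\ref{square}), we have $\gamma\cdot ja=ja$.

Next let $f_k\colon\CC P^2\to\BSO(2)\to\BSO(5)$ classify $\cO(2k)\oplus\RR^3$. This bundle is trivial over $\CC P^1$ and has $p_1=4k^2$. So $f_k=(k^2a)\circ c$, where $c\colon\CC P^2\to S^4$ is the collapse map. Lemma~\ref{gt} gives $\gamma\cdot jf_1=jf_q$. Combining the two computations,
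\[
(ja)\circ c~=~(q^2ja)\circ c\qquad\text{in }[\CC P^2,\cY]_\ast~.
\]
By the Puppe sequence of the Hopf map $\eta$, the difference $(q^2-1)ja$ lies in the image of $(\Sigma\eta)^*\colon\pi_3\cY\to\pi_4\cY$. Since $2\Sigma\eta=0$, we get $2(q^2-1)ja=0$. Take $q=3$ if $p=2$, and $q=2$ otherwise. This gives $16ja=0$ and $6ja=0$ respectively.
\end{proof}

\subsection{The integral operad}

It remains to show that nothing is lost, in degree three, by testing against $p$-finite operads.

\begin{lemma}\label{detect}
An element of $\pi_3\Aut(\cE_5)$ which vanishes in $\pi_3\Aut(\sF_{\cE_5})$ for every prime $p$ is zero.
\end{lemma}

\begin{proof}
Let $\cO$ be $\cE_5$, its rationalization $\cE_5^\QQ$, or its $p$-completion $\cE_5^{\wedge}$. We base all spaces of maps from $\cE_5$ to $\cO$ at the canonical map. By G\"oppl and Weiss \cite{gow}, $\Map(\cE_5,\cO)$ is the limit of a tower of spaces $\Map_k(\cE_5,\cO)$ of maps defined up to arity $k$. The first stage is contractible. The $k$th fiber is a space of $\Sigma_k$-equivariant sections, prescribed on the boundary, of a fibration over the Fulton--MacPherson model of $\cE_5(k)$, which is a compact manifold with a free action. The fiber of this fibration is the total fiber of the cube $S\mapsto\cO(S)$, for $S\subset\{1,\dots,k\}$.

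This cube is split, so the homotopy groups of its total fiber are the joint kernels of the forgetful maps on $\pi_*\cO(k)$. The spaces $\cE_5(k)$ are $3$-connected and of finite type. Induction over cells and over $k$ now shows that, for $i\geq3$, the group $G_{i,k}:=\pi_i\Map_k(\cE_5,\cE_5)$ is finitely generated and
\[
\pi_i\Map_k(\cE_5,\cE_5^\QQ)\cong G_{i,k}\ot\QQ~,\qquad\pi_i\Map_k(\cE_5,\cE_5^\wedge)\cong G_{i,k}\ot\ZZ_p~.
\]
(See \cite[\S7]{kk1} for a general treatment of this tower and its localizations.)

We first show that the given element vanishes in each $G_{3,k}$. The stages $(\mathbb F_p)_s$ of the Bousfield--Kan tower \cite{bk} are lax symmetric monoidal functors, and Postnikov truncation preserves products. So the $\tau_{\leq s}(\mathbb F_p)_s\cE_5$ form a tower of $p$-finite operads under $\cE_5$, with limit $\cE_5^\wedge$. Hence $\Aut(\cE_5)\to\Map(\cE_5,\cE_5^\wedge)$ factors through $\Aut(\sF_{\cE_5})$. The element thus vanishes in $G_{3,k}\ot\ZZ_p$ for all $p$, and so in $G_{3,k}$.

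By the Milnor sequence, it remains to see that $\lim^1_kG_{4,k}=0$. Fresse, Turchin, and Willwacher \cite[Corollary~5 and the discussion following it]{ftw} identify $\pi_i\Map(\cE_n,\cE_n^\QQ)$, for $i\geq1$, with the graph homology $H_i(\mathrm{GC}_n^2)$. Its part of loop order one lies in the degrees $n-l$ with $l\geq 1$ and $l\equiv2n+1\bmod4$. Its part of loop order $g\geq2$ lies in degrees at least $g(n-3)+2$. For $n=5$ these degrees are at most $2$ or at least $6$, so
\[
\pi_4\Map(\cE_5,\cE_5^\QQ)=0~.
\]
The tower of finite-dimensional vector spaces $G_{4,k}\ot\QQ$ therefore has limit zero, and so is pro-zero. It follows that the image of $G_{4,l}\to G_{4,k}$ is finite for $l$ large. The tower $G_{4,k}$ is thus Mittag-Leffler.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.rot}]
By Proposition~\ref{padic} and Lemma~\ref{detect}, the class $48a$ vanishes in $\pi_4\BAut(\cE_5)$. It is $96$ times a generator.
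\end{proof}

\section{A symmetry of factorization homology}\label{sec.sym}

We now integrate the nullhomotopy just obtained over manifolds. Fix a map $g\colon S^3\to\SO(5)$ representing $96$ times a generator.

\subsection{The symmetry}

\begin{definition}
For $n\geq5$, a \emph{$\theta$-framing} of a smooth $n$-manifold $N$ is a lift of its tangent classifier along $S^3\times\BO(n-5)\to\BO(n-5)\to\BO(n)$. Equivalently, it is a map $f\colon N\to S^3$ together with five pointwise independent vector fields. We write $\disk_n^\theta\subset\mfld_n^\theta$ for the resulting $\infty$-categories.
\end{definition}

\begin{construction}\label{alpha}
For each point $W\in\BO(5)$, the operad of $W$-framed disks is a copy of $\cE_5$. It comes with a forgetful map to $\disk_5^{\sm}$ which sends its color to $W$. Restrict this family along the map $S^4\to\BO(5)$ adjoint to $g$. By Theorem~\ref{thm.rot} the resulting family of operads can be trivialized, and we fix a pointed trivialization. The forgetful maps then constitute a pointed map
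\[
S^4\longrightarrow\Alg_{\cE_5}(\disk_5^{\sm})^\sim
\]
to the maximal $\infty$-subgroupoid, whose underlying family of objects is the given map to $\BO(5)$. Looping gives a family, indexed by $S^3$, of automorphisms of the $\cE_5$-algebra $\RR^5$, with underlying family $g$.

Such a family is a symmetric monoidal automorphism of the forgetful functor $\disk_5^\theta\to\disk_5^{\sm}$. Take its product with the identity of $\disk_{n-5}^{\sm}$. By~(\ref{additivity}) we obtain, for each $n\geq5$, a symmetric monoidal automorphism $\alpha$ of the forgetful functor $u\colon\disk_n^\theta\to\disk_n^{\sm}$. These automorphisms are compatible with products:
\begin{equation}\label{product}
\alpha_{U\times S}~\simeq~\alpha_U\times{\sf id}_S~,
\end{equation}
naturally and monoidally in each of $U\in\disk_n^\theta$ and $S\in\disk_b^{\sm}$. Since $E_N\simeq\int_Ny\circ u$, applying factorization homology extends $\alpha$ to a symmetric monoidal natural automorphism
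\[
\alpha_N\colon E_N\longrightarrow E_N~,\qquad N\in\mfld_n^\theta~.
\]
In particular, $\alpha$ acts on the pair $(A_{\partial V},E_V)$ for each compact $\theta$-framed manifold $V$.
\end{construction}

\begin{lemma}\label{tangent}
The automorphism $|\alpha_N|$ of the tangent classifier covers the identity of $N$, and acts on the span of the five vector fields by $g\circ f$. This identification is natural and monoidal in $N$.
\end{lemma}

\begin{proof}
Both descriptions define symmetric monoidal automorphisms of the tangent classifier $\mfld_n^\theta\to\spaces_{/\BO(n)}$. This functor is left Kan extended from disks, and the monoidal structure on its target is the coproduct. It is therefore enough to compare them on connected disks, where they agree by construction.
\end{proof}

\subsection{Realization by diffeomorphisms}

\begin{prop}\label{realize}
Let $C$ be a connected $\theta$-framed $(n-3)$-handlebody of dimension $n\geq6$. The automorphism $\alpha$ of $(A_{\partial C},E_C)$ is homotopic to the automorphism induced by a diffeomorphism $H$ of $C$. Consequently $H$ is homotopic to the identity as a map of pairs $(C,\partial C)$, by a homotopy which identifies its derivative with $g\circ f$.
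\end{prop}

\begin{proof}
By Theorem~\ref{convergence}, $\alpha_C$ is induced by an embedding $e\colon C\hookrightarrow\mathring C$. By Lemma~\ref{tangent} it is homotopic to the identity, and so it is a simple homotopy equivalence. Let $W=C\smallsetminus e(\mathring C)$. The manifold $C$ is built from its boundary by handles of index at least $3$. So $W$ and its two ends are connected and have fundamental group $\pi_1C$. By excision in universal covers and duality, $W$ is an $s$-cobordism, hence a product. Therefore $e$ is isotopic to a diffeomorphism $H$, which we take to preserve a collar. Now $H$ and $\alpha$ agree on $E_C$, and Corollary~\ref{rigid} shows that they agree on the pair. The last assertion follows from Lemma~\ref{tangent}.
\end{proof}

The basic example is $S^3\times D^3$. We $\theta$-frame it by the projection to $S^3$, a parallelization of $S^3$, and two constant vector fields on $D^3$. Let $h$ be the restriction to $S^3\times S^2$ of the resulting diffeomorphism $H$. For $r\in\ZZ$, let $B_r$ be the mapping torus of $h^r$.

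\begin{cor}\label{torus}
There is a homotopy equivalence $B_r\simeq S^3\times S^2\times S^1$. If $x\in H^2(B_r)$ is the class of the factor $S^2$, then $\langle x\,p_1(B_r),[B_r]\rangle=\kappa r$ for a constant $\kappa\neq0$.
\end{cor}

\begin{proof}
The mapping torus of $H^r$ has boundary $B_r$, and as a pair it is homotopy equivalent to $S^3\times(D^3,S^2)\times S^1$. Its stable tangent bundle is clutched by $g^r$. So its first Pontryagin class is $\pm192r$ times the generator of $H^4(S^3\times S^1)$.
\end{proof}

\subsection{Pushforward}

We next lift $h$ to bundles which need not extend over $S^3\times D^3$. Let $F$ be a closed smooth $b$-manifold with a smooth $\TT$-action. Let $J=S^3\times_\TT F$ be the bundle over $S^2$ associated to the Hopf fibration, and let $P=S^3\times J$. Give $P\times\RR$ the $\theta$-framing lifted from the collar $S^3\times S^2\times\RR$ of $S^3\times D^3$. Since $h$ is homotopic to the identity, it lifts to an automorphism of the principal $\TT$-bundle $S^3\times S^3$. This lift induces a diffeomorphism $\widetilde h$ of $P$.

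\begin{prop}\label{transfer}
The automorphisms $\alpha$ and $\widetilde h$ of the algebra $A_P$ are homotopic.
\end{prop}

\begin{proof}
Let $\disk_6^\TT\subset\mfld_6^\TT$ be the $\infty$-categories of smooth disks and manifolds equipped with a principal $\TT$-bundle. Write $E_N^\TT$ for the presheaf on $\disk_6^\TT$ determined by $N\in\mfld_6^\TT$.

We first compare the two automorphisms on the base. The functor $\disk_6^\TT\to\disk_6^{\sm}$ is the right fibration classified by $U\mapsto\Map(U,\sB\TT)$. So a presheaf on $\disk_6^\TT$ is a presheaf $X\in\cP_6$ together with a map $|X|\to\sB\TT$. On unital presheaves this description is symmetric monoidal, and so a unital algebra is a unital algebra $A$ in $\cP_6$ with a map $|A|\to\sB\TT$. By Lemma~\ref{tangent}, $\alpha$ lifts to a symmetric monoidal automorphism $\alpha^\TT_N$ of $E_N^\TT$, for $N$ equipped with both a $\theta$-framing and a $\TT$-bundle. The nonempty fibers of the forgetful map between spaces of algebra automorphisms
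\[
\Aut\bigl(E^\TT_{S^3\times S^2\times\RR}\bigr)\longrightarrow\Aut\bigl(A_{S^3\times S^2}\bigr)
\]
are equivalent to $\Map(S^3\times S^2,\TT)$, which is connected. By Proposition~\ref{realize}, $\alpha^\TT$ and the lift of $h$ have homotopic images. They are therefore homotopic.

We now pass to total spaces. Let $\Phi\colon\mfld_6^\TT\to\mfld^{\sm}_{6+b}$ take the associated $F$-bundle. Let $\Phi_!\colon\Psh(\disk_6^\TT)\to\cP_{6+b}$ be the colimit preserving symmetric monoidal extension of $U\mapsto E_{\Phi U}$. Pushforward gives $\Phi_!E_N^\TT\simeq E_{\Phi N}$, naturally and monoidally in $N$. So $\Phi_!$ carries the lift of $h$ to $\widetilde h$, and it remains to identify $\Phi_!\alpha_N^\TT$ with $\alpha_{\Phi N}$.

Both are automorphisms of the symmetric monoidal functor $N\mapsto E_{\Phi N}$ on $\theta$-framed $6$-manifolds with a $\TT$-bundle. By pushforward, this functor is factorization homology with coefficients in its restriction to disks. It is thus enough to compare them on disks. By~(\ref{additivity}), applied to $\sB\TT\to\BO(0)$, the restriction to disks is a $\sB\TT$-indexed family of $\disk_6^\theta$-algebras. This family is the composite
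\[
\sB\TT\xrightarrow{~F~}\mfld_b^{\sm}\xrightarrow{~\Psi~}\Alg_{\disk_6^\theta}(\cP_{6+b})~,\qquad\Psi(S)(U)=E_{U\times S}~.
\]
The two automorphisms are restricted from two automorphisms of $\Psi$, given by $\alpha_U\times{\sf id}_S$ and by $\alpha_{U\times S}$. These agree on $\disk_b^{\sm}$ by~(\ref{product}). Finally, $\Psi$ is left Kan extended from $\disk_b^{\sm}$. This follows from pushforward along $U\times S\to S$, because sifted colimits of algebras are computed objectwise. So the two automorphisms of $\Psi$ agree.
\end{proof}

\section{Factorization homology and $\rho$-invariants}\label{sec.rho}

Throughout this section $n=2s+5$ with $s\geq1$, and manifolds are oriented.

\subsection{$\rho$-invariants}

Fix a group $\Gamma$ and a class function $\tau\colon\Gamma\to\CC$ of one of two kinds. Either $n\equiv3\bmod4$ and $\tau$ is the characteristic function of the identity, or $\Gamma$ is finite and $\tau$ is arbitrary. For a compact $(n+1)$-manifold $W$ over $\sB\Gamma$, let $\sign_\tau W$ be the $L^2$-signature in the first case, and $|\Gamma|^{-1}\sum_\gamma\tau(\gamma)\sign(\gamma,\widetilde W)$ in the second.

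A closed topological $n$-manifold $N$ over $\sB\Gamma$ has an invariant $\rho_\tau(N)\in\CC$; see \cite{cw} and \cite[\S14B]{wall}. It is additive under disjoint union, changes sign with the orientation, and satisfies
\begin{equation}\label{bound}
\rho_\tau(\partial W)=\sign_\tau W-\tau(1)\sign W~.
\end{equation}
Suppose the map to $\sB\Gamma$ factors through a cyclic subgroup $\langle t\rangle$ of order $m$. Then some number $\ell>0$ of copies of $N$ bound a manifold $W$ over $\sB\langle t\rangle$, and~(\ref{bound}) gives
\begin{equation}\label{cyclic}
\rho_\tau(N)=\frac1m\sum_{j=1}^{m-1}\bigl(\tau(t^j)-\tau(1)\bigr)\,\sigma(t^j)~.
\end{equation}
Here $\sigma(t^j)=\ell^{-1}\sign(t^j,\widetilde W)$ is the Atiyah--Singer invariant of the $m$-fold cover.

Suppose further that $N$ is a principal circle bundle over a smooth manifold $B$, with Euler class $e$, whose fiber maps to $t$. The $m$-fold cover is then a circle bundle with rational Euler class $e/m$. The $G$-signature theorem, applied to its disk bundle \cite[\S7]{as}, gives
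\begin{equation}\label{coth}
\sigma(t^j)=\pm\Bigl\langle\coth\Bigl(\frac em+\frac{\pi ij}m\Bigr)L(B),[B]\Bigr\rangle+\epsilon~.
\end{equation}
The sign depends only on conventions. The term $\epsilon$ is, up to sign, the equivariant signature of the disk bundle, so $|\epsilon|\leq\dim H_*(B;\QQ)$.

We will only need $\rho$-invariants up to bounded error, and to this precision they are additive under cutting and pasting.

\begin{lemma}\label{cut}
Let $X_1,X_2,Y_1,Y_2$ be compact $n$-manifolds with $\partial X_i=Q=-\partial Y_j$, where $Q$ is smooth. Suppose they have maps to $\sB\Gamma$ which agree on $Q$. Then
\[
\Bigl|\sum_{i,j}(-1)^{i+j}\rho_\tau(X_i\cup_QY_j)\Bigr|
\]
is bounded by a constant depending only on $Q$ and $\tau$.
\end{lemma}

\begin{proof}
Take the product of $Q$ with an octagon. Along four alternate sides, attach $X_1\times I$, $Y_1\times I$, $X_2\times I$, and $Y_2\times I$, in this cyclic order. The result is a manifold $W$ over $\sB\Gamma$ whose boundary is the alternating sum of the $X_i\cup Y_j$. Let $W_0\subset W$ be the disjoint union of the four attached pieces. It deforms into $\partial W$, so its homology lies in the radical of the intersection form. By excision, $H_*(W,W_0)\cong H_{*-1}(Q)^{\oplus3}$ with any coefficients. So both signatures in~(\ref{bound}) are bounded in terms of $\tau$ and the number of cells of $Q$.
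\end{proof}

\subsection{Substitutes with large $\rho$-invariant}

For $t\in\Gamma$ of finite order, set
\[
\Lambda_t(\tau)=\sum_{b\in\ZZ\smallsetminus0}\frac{\tau(t^b)-\tau(1)}{b^{s+1}}~.
\]

\begin{prop}\label{main}
For each $m\geq2$ there are a connected parallelizable $n$-dimensional $2$-handlebody $V$, a homomorphism $\psi\colon\pi_1V\to\ZZ/2m$, substitutes $V_r$ for $V$ indexed by $r\in\ZZ$, and a constant $c_m\neq0$, with the following property. Let $t\in\Gamma$ have order $m$. Let $V$ be embedded, preserving orientation, in a closed manifold $M$ over $\sB\Gamma$, so that $\pi_1V\to\Gamma$ is $v\mapsto t^{\psi(v)}$. Then replacing $V$ with $V_r$ changes $\rho_\tau(M)$ by
\[
c_m\,\Lambda_t(\tau)\,r+O(1)~,
\]
where the error is bounded independently of $r$ and $M$.
\end{prop}

\begin{proof}
We first construct closed examples. Let $y_1,\dots,y_{s-1}$ be the standard generators of $H^2((S^2)^{s-1})$. Let $F$ be the principal circle bundle over $(S^2)^{s-1}$ with Euler class $2m\sum y_i$, and let $\TT$ act on $F$ through its $2m$th power. With a suitable sign for $x$, the manifold $J=S^3\times_\TT F$ is the circle bundle over $(S^2)^s$ with Euler class
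\[
e=2m(x+y_1+\dots+y_{s-1})~.
\]
Its fundamental group is $\ZZ/2m$, generated by the fiber. We parallelize $J\times\RR$ using the constant vector fields on $S^2\times\RR\subset\RR^3$ and a trivialization of the vertical bundle, which is pulled back from the trivial bundle $\RR\oplus T(S^2)^{s-1}$.

The framed bordism group $\Omega^{\sf fr}_{2s+1}(\sB\ZZ/2m)$ is finite. So some number $\ell>0$ of copies of $J$ bound a connected stably framed manifold $X$ over $\sB\ZZ/2m$. As $X$ has even dimension, the obstruction to destabilizing its framing relative to the boundary is half of the relative Euler number. We remove it by connected sums with copies of $S^2\times S^{2s}$ or $S^1\times S^{2s+1}$. Then $Y=S^3\times X$ has a $\theta$-framing which restricts, near each of its $\ell$ boundary components $P=S^3\times J$, to that of Proposition~\ref{transfer}.

Let $N=Y\cup Y$ be the double. Let $N_r$ be obtained by gluing instead with $\widetilde h^r$ on every boundary component. The automorphism $\alpha^r$ acts on the pair $(A_{\partial Y},E_Y)$. By Proposition~\ref{transfer}, it is homotopic to $\widetilde h^r$ on $A_{\partial Y}=A_P^{\ot\ell}$. Hence the module $E_Y$ is equivalent to its restriction along $\widetilde h^r$, and excision gives an equivalence
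\[
\varphi_r\colon E_N\longrightarrow E_{N_r}~.
\]
The underlying map $|\varphi_r|$ is a map of homotopy pushouts which is homotopic to a diffeomorphism on each of the three pieces. It is therefore simple.

Let $V\subset N$ be the union of the handles of index at most $2$. It is parallelizable, since $N=\partial(Y\times I)$ is stably parallelizable. Let $\psi$ be given by the fold map $N\to Y\to\sB\ZZ/2m$. Let $V_r$ be the substitute obtained from $\varphi_r$ by Proposition~\ref{concentrate}.

We now compute. Map $N$ to $\sB\langle t\rangle$ through $\psi$, and $N_r$ through the inverse of $|\varphi_r|$. Apply Lemma~\ref{cut} to $V_r$, $V$, and the complements of $V$ in $M$ and in $N$. It shows that the change in $\rho_\tau(M)$ is $\rho_\tau(N_r)+O(1)$.

Apply Lemma~\ref{cut} again, with $Q=\partial Y\sqcup\partial Y$. Take $X_1$ to be the mapping cylinder of $\widetilde h^r$, take $Y_1=Y\sqcup Y$, and take $X_2=Y_2=\partial Y\times I$. The map to $\sB\langle t\rangle$ extends over $X_2$ and $Y_2$, because on every component of $Q$ it sends the circle fiber to $t$. The manifolds $X_2\cup Y_1$ and $X_2\cup Y_2$ do not depend on $r$, and have only finitely many homotopy classes of maps to $\sB\langle t\rangle$. So up to bounded error, $\rho_\tau(N_r)$ is the sum of the $\rho$-invariants of $\ell$ identically oriented copies of the mapping torus of $\widetilde h^r$.

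This mapping torus is the circle bundle over $B=B_r\times(S^2)^{s-1}$ with Euler class $e$, and its fiber maps to $t$. By Corollary~\ref{torus}, the homology of $B$ is independent of $r$ and $x^2=0$. Thus $e^{s+1}=0$ and $(e/m)^s=2^ss!\,xy_1\cdots y_{s-1}$. Also $L(B)=1+p_1(B_r)/3$. Formula~(\ref{coth}) becomes
\[
\sigma(t^j)=\pm\frac{2^s\kappa r}{3}\,\coth^{(s)}\Bigl(\frac{\pi ij}m\Bigr)+O(1)~.
\]
Differentiating the partial fraction expansion of $\coth$ gives
\[
\coth^{(s)}\Bigl(\frac{\pi ij}m\Bigr)=(-1)^ss!\Bigl(\frac m{\pi i}\Bigr)^{s+1}\sum_{b\equiv j\bmod m}\frac1{b^{s+1}}~.
\]
Substituting in~(\ref{cyclic}) yields the stated formula.
\end{proof}

We record that the leading coefficient is often nonzero.

\begin{lemma}\label{nonzero}
Let $\Gamma$ be finite, and let $\tau$ be a nonzero class function with
\begin{equation}\label{parity}
\tau(1)=0\qquad\text{and}\qquad\tau(\gamma^{-1})=(-1)^{s+1}\tau(\gamma)\quad\text{for all }\gamma\in\Gamma~.
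\end{equation}
Then $\Lambda_t(\tau)\neq0$ for some $t\neq1$.
\end{lemma}

\begin{proof}
We have $\Lambda_t(\tau)=2\sum_{b\geq1}\tau(t^b)b^{-s-1}$. Choose $t$ to maximize $|\tau(t)|$. The first term then dominates, since $\sum_{b\geq2}b^{-2}<1$.
\end{proof}

\begin{construction}\label{moore}
Let $M$ be a closed connected $n$-manifold, and let $t\in\pi_1M$ have order $m\geq2$. Consider the composite
\[
S^1\cup_{2m}D^2\longrightarrow S^1\cup_mD^2\longrightarrow M
\]
which sends the circle to $t$. The first map has degree two on the $2$-cell, so the composite kills $w_2(M)$. Let $U$ be a parallelizable $n$-dimensional $2$-handlebody homotopy equivalent to $S^1\cup_{2m}D^2$. The homomorphism $\psi$ of Proposition~\ref{main} is induced by a map $V\to U$, as $V$ has a $2$-dimensional spine. Lemma~\ref{embed} gives orientation preserving embeddings
\[
V\subset U\subset M^{(2)}
\]
whose composite induces $v\mapsto t^{\psi(v)}$.
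\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm.torsion}]
Let $\Gamma=\pi_1M$. In case (1), let $\tau$ be the characteristic function of the identity, and let $t\neq1$ have finite order. Here $s+1$ is even, so $\Lambda_t(\tau)<0$. In case (2), $s+1$ is odd, and the hypothesis provides a nonzero $\tau$ satisfying~(\ref{parity}). Choose $t$ by Lemma~\ref{nonzero}.

Embed $V$ in $M$ by Construction~\ref{moore}, and let $M_r$ be obtained by replacing it with $V_r$. By Lemma~\ref{replace}, $M_r$ has the same simple homotopy type and the same presheaves as $M$. By Proposition~\ref{main}, the numbers $\rho_\tau(M_r)$ are unbounded. A homeomorphism type accounts for only finitely many of them. Indeed, $\rho_\tau$ depends additionally only on an orientation and, in case (2), on one of finitely many identifications of the fundamental group with $\Gamma$.
\end{proof}

\section{Factorization homology and the Wall group}\label{sec.wall}

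We finish by locating our substitutions in the surgery exact sequence, for which we refer to \cite{wall} and \cite{ks}. Let $M$ be a closed connected oriented topological manifold of dimension $n\geq6$. Write $\Gamma=\pi_1M$ and $L=L^s_{n+1}(\ZZ\Gamma)$.

\begin{definition}
An element $x\in L$ is \emph{invisible} if there are a $2$-handlebody $U\subset M^{(2)}$ of codimension zero, possibly disconnected, and an element $y$ of the Wall group of $U$ mapping to $x$, with the following property. The manifold $y\cdot U$ is homeomorphic, relative to the boundary, to one obtained from $U$ by replacing finitely many disjoint submanifolds with substitutes.
\end{definition}

In this situation $x\cdot M$ is obtained from $M$ by replacing $U$ with $y\cdot U$. So $\EE_{x\cdot M}\simeq\EE_M$ by Lemma~\ref{replace}. If $M$ is smooth, then $x\cdot M$ has a smooth structure with the same smooth presheaf as $M$. Since $2$-handlebodies can be made disjoint, a sum of invisible elements is invisible.

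\subsection{Finite fundamental groups}

\begin{proof}[Proof of Theorem~\ref{thm.wall} for $\Gamma$ finite]
We use Wall's rational calculation of $L$ \cite[\S13A]{wall}. If $n$ is even then $L$ is finite, and there is nothing to prove. Let $n=2s+5$. Then $L$ is finitely generated. Set $\cL=(L/L_{n+1}(\ZZ))\ot\RR$. The real linear maps $\cL\to\CC$ are exactly the multisignatures $\sign_\tau$ for $\tau$ satisfying~(\ref{parity}). For such $\tau$, formula~(\ref{bound}) gives $\rho_\tau(x\cdot M)-\rho_\tau(M)=\pm\sign_\tau x$.

Fix $t\in\Gamma$ of order $m\geq2$, and take $V\subset U\subset M^{(2)}$ as in Construction~\ref{moore}. The rational cohomology of $(U,\partial U)$ is concentrated in the odd degree $n$. So the group $[U/\partial U,\GTop]$ of normal invariants has a finite order $d$. Take $d$ disjoint isotopic copies of $V$ in $U$, and replace each with $V_r$. This gives a simple structure on $U$ relative to the boundary. Its normal invariant is a sum of $d$ equal terms, hence zero. By the surgery exact sequence, it has the form $y\cdot U$. The image $x_{t,r}\in L$ of $y$ is invisible. Applying Proposition~\ref{main} to each of the $d$ copies gives
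\[
\sign_\tau x_{t,r}=\pm d\,c_m\,\Lambda_t(\tau)\,r+O(1)~.
\]
So $x_{t,r}/r$ converges in $\cL$, as $r\to\pm\infty$, to a vector $v_t$. By Lemma~\ref{nonzero}, the $v_t$ span $\cL$.

The convex cone generated by the invisible elements contains every $\pm v_t$ in its closure. It is therefore dense, and so it is all of $\cL$. It follows that each $x\in L$ has a positive multiple which is the sum of an invisible element and an element of $L_{n+1}(\ZZ)$. The latter group acts trivially on closed topological manifolds.
\end{proof}

\subsection{The assembly map}

The next result needs no hypothesis on $\Gamma$.

\begin{prop}\label{homological}
Let $i\geq1$, and suppose $j:=n+1-4i\geq3$. For each $z\in H_j(\Gamma;\QQ)$ there is an element $x\in L$, all of whose integer multiples are invisible, which is rationally a nonzero multiple of the image of $z$ under~(\ref{assembly}).
\end{prop}

\begin{proof}
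Let $M^\sharp$ be the homotopy fiber of $w_2\colon M\to K(\ZZ/2,2)$. Its fundamental group $\Gamma^\sharp$ surjects onto $\Gamma$ with kernel of order at most two. So a nonzero multiple of $z$ is represented by a closed connected stably parallelizable manifold $Z$ over $\sB\Gamma^\sharp$. Let $K$ be a K3 surface, and set
\[
N=S^3\times Z\times K^{i-1}~.
\]
This is a spin $n$-manifold. The factor $S^3\times Z$ is parallelizable, so $N$ has a $\theta$-framing for which $f\colon N\to S^3$ is the projection.

Write $N=V\cup_QC$, where $V$ is the union of the handles of index at most $2$. Then $V$ is parallelizable, and the homomorphism $\pi_1V=\pi_1Z\to\Gamma^\sharp$ is induced by a map $V\to M^\sharp$. By Lemma~\ref{embed}, we may regard $V$ as a submanifold of $M^{(2)}$. Let $H$ be the diffeomorphism of $C$ given by Proposition~\ref{realize}. Let $V^r$ be $V$ with its boundary reparametrized by $H^r|_Q$. The automorphism $\alpha^r$ acts on $(A_Q,E_V)$, and it agrees with $H^r|_Q$ on $A_Q$. So $V^r$ is a substitute for $V$; the underlying map is simple because it is homotopic to the identity.

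It remains to identify $V^r$. The homotopy from the identity to $H^r$ defines a simple homotopy equivalence $G_r\colon C\times I\to C\times I$. It preserves $Q\times I$ and is a diffeomorphism on both ends. Its normal invariant lies in the finitely generated group $[\Sigma C_+,\GTop]$, and is linear in $r$. The image of this invariant in $[\Sigma C_+,\sB\Top]$ is the bundle clutched by the derivative, which is $(g\circ f)^{\pm r}$. Now $\GTop\to\sB\Top$ is a rational equivalence, and $g$ has infinite order in $\pi_3\Top$. Hence there are an integer $r_0\neq0$ and a class $\nu\in[\Sigma N_+,\GTop]$, pulled back through $f$ from a nonzero element of $\pi_4(\GTop)$, such that $G_{kr_0}$ has normal invariant $k\nu|_C$ for all $k\in\ZZ$.

By relative transversality, $k\nu$ is represented by a normal map to $N\times I$ which is a homeomorphism on the ends and equals $G_{kr_0}$ over $C\times I$. Its part over $V\times I$ is a normal cobordism, relative to $Q$, from $V$ to $V^{kr_0}$. Since $G_{kr_0}$ is a simple homotopy equivalence and $\pi_1V\cong\pi_1N$, this part carries the whole surgery obstruction. Thus
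\[
V^{kr_0}\cong ky\cdot V~,
\]
where $y$ is the surgery obstruction of $\nu$. Let $x\in L$ be the image of $y$. All multiples of $x$ are invisible. By the characteristic class formula for surgery obstructions \cite[\S13B]{wall}, $x$ is rationally a nonzero multiple of the assembly of the image in $H_*(\Gamma;\QQ)$ of
\[
L(Z\times K^{i-1})\cap[Z\times K^{i-1}]~.
\]
This image is $(-16)^{i-1}[Z]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.wall} for (\ref{assembly}) surjective]
For $j\leq2$ the map $H_j(M;\QQ)\to H_j(\Gamma;\QQ)$ is surjective. So the classes of degree at most two in~(\ref{assembly}) assemble, up to multiples, to surgery obstructions of normal maps to $M\times I$ relative to the boundary. These obstructions act trivially on $M$. By Proposition~\ref{homological}, each $x\in L$ therefore has a positive multiple which is the sum of an invisible element and an element acting trivially.
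\end{proof}

To conclude, we distinguish some of the manifolds produced by Proposition~\ref{homological}. The argument is an instance of Weinberger's higher $\rho$-invariant \cite{weinberger}.

\begin{proof}[Proof of Theorem~\ref{thm.all}]
Let $R\subset\RR^{n+1}$ be a smooth regular neighborhood of the $2$-skeleton of the $(n-3)$-torus, and let $M=\partial R$. The manifold $R$ is built from $M$ by handles of index at least $n-1\geq5$. So $\Gamma=\ZZ^{n-3}$ and $H^3(M;\QQ)=0$. For this group, (\ref{assembly}) is an isomorphism \cite{shaneson}. Apply Proposition~\ref{homological}, with $i=1$, to a generator of $H_{n-3}(\Gamma;\QQ)\cong\QQ$. We get an element $x\in L$ whose component $\overline x\in H_{n-3}(\Gamma;\QQ)$ is nonzero. The manifolds $M_k=kx\cdot M$ have smooth structures for which all of their smooth and topological presheaves are equivalent to those of $M$. We show that a homeomorphism $u\colon M_l\to M_k$ forces $k=\pm l$.

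Attach to $R$ a normal cobordism from $M$ to $M_k$. This gives a stably parallelizable manifold $W_k$ and a normal map $(W_k,M_k)\to(R,M)$. It is a homotopy equivalence on the boundary, and its surgery obstruction is $kx$. Let $W=W_k\cup_uW_l$. The two normal maps glue to a degree one map $W\to D$. Here $D$ is the Poincar\'e complex obtained by gluing two copies of $R$ along the self-equivalence of $M$ induced by $u$.

The complex $D$ has dimension $n+1$, and its cells have dimension at most $2$ or at least $n-1$. So the projection from the chain complex of its universal cover onto the part in degrees at most $2$ is an algebraic nullcobordism, and the symmetric signature of $D$ vanishes. The symmetric signature of $W$ is then the class of the kernel of $W\to D$, which is the symmetrization of $kx\pm l\,u_*x$ \cite{ranicki}. Symmetrization is a rational isomorphism, and $u_*$ acts on $H_{n-3}(\Gamma;\QQ)$ by a sign. Hence the component of this signature in $H_{n-3}(\Gamma;\QQ)$ is a nonzero multiple of $(k\pm l)\overline x$.

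On the other hand, $W$ is a closed manifold, so this component is a multiple of the image of $p_1(W)\cap[W]$. The rational class $p_1(W)$ vanishes on $W_k$ and on $W_l$. By Mayer--Vietoris it comes from $H^3(M_k;\QQ)=0$. Therefore $k\pm l=0$.
\end{proof}

\end{document}
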